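\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\title[The critical state of biased activated random walks]{The self-organized critical state of biased Activated Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the stationary state of activated random walks with a drift has an infinite volume limit, in every dimension and for every sleep rate. Its correlations decay faster than any power. On the plane we also find its avalanche exponents: an avalanche has at least $n$ jumps with probability $n^{-3/7+o(1)}$, and covers at least $n$ sites with probability $n^{-1/2+o(1)}$.
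\end{abstract}

\maketitle

\section{Introduction}

In the activated random walk (ARW) model on $\Z^d$, every particle is active or asleep. An active particle jumps at rate one, with steps drawn from a law $\kappa$ on the $2d$ unit vectors. When alone it falls asleep at rate $\lambda\in(0,\infty)$, and it wakes when another particle arrives. To drive the system on a finite set $V$, we add an active particle and wait until all particles sleep, deleting those that leave $V$. The resulting cascade is an \emph{avalanche}. Let $\pi_V$ be the law of the state reached from $\one_V$, the configuration with one active particle per site. Levine and Liang \cite{LL} showed that $\pi_V$ is stationary for this chain, wherever the particles are added.

Early work concerned the critical density of the infinite system. It is at most one \cite{Shellef,AG}, and in fact smaller; see \cite{Taggi,RT} for biased walks and \cite{AFG} for symmetric ones. The motivation behind this work is self-organized criticality. One expects $\pi_V$ to converge, as $V\uparrow\Z^d$, to a single state whose avalanches obey power laws. Levine and Silvestri \cite{LS} conjecture this convergence for simple random walk. In one dimension the density is known to converge \cite{HJJ}, and avalanches are known to be heavy tailed \cite{JJM}. Exponents have been found where particles can only move forward, so that the stationary state is a product measure: see \cite{CR} for ARW on the line, and the heuristic derivations \cite{PB,KMT} of the exponent $10/7$ for a directed sandpile on the plane.

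We prove the convergence for every walk with a drift, however small, and compute the avalanche exponents of the limit on the plane. Particles may step backwards, so the limit is not explicit. The drift is used throughout, and we obtain nothing for symmetric walks.

We work in the graphical representation of \cite{RS}; see also \cite[Section 2]{Rolla} and \cite[Section 1]{LL}. Each site has an i.i.d.\ stack of instructions. An instruction is ``sleep'' with probability $p=\lambda/(1+\lambda)$, and ``jump by $e$'' with probability $(1-p)\kappa(e)$. Toppling a site that holds an active particle executes its next instruction. A sleep instruction has no effect if the particle is not alone. An \emph{execution} is a sequence of topplings, and its \emph{odometer} counts the jumps from each site. We use four properties.
\begin{enumerate}
\item[(P1)] All executions that stabilize $\eta$ in $V$ have the same final state and the same odometer $u_V(\eta)$, which is increasing in $\eta$ and in $V$. At any point of an execution, the unread instructions are i.i.d.\ and independent of the past.
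\item[(P2)] If sleeping particles may also be woken and toppled, any sequence that ends in a stable state has odometer at least $u_V(\eta)$.
\item[(P3)] If an execution ends with $W\subset V$ stable, and $g$ counts the particles it sends into each site of $W$ from outside, then its odometer on $W$ is $u_W(\eta+g)$. This follows from (P1); compare \cite{JJM}.
\item[(P4)] Given $U\subset V$, we may \emph{freeze} the sites outside $U$, toppling them only when they hold two or more particles. The result is the \emph{$U$-stabilization}, for which (P1) and (P3) hold with the same proofs. This is the weak stabilization of \cite{ST}.
\end{enumerate}

The starting point is the comparison with internal DLA used in \cite{Shellef,LL}: a particle that always has company cannot sleep. So a particle added far downstream, in a region full of active particles, walks out of the system and has no effect on the law of the final state. We show that a small part of any avalanche can be turned into such particles. This makes the influence of the boundary subcritical, although the avalanches themselves are critical, and a contraction argument in the style of path coupling \cite{BD} gives the limit.

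\section{Results}

We assume throughout that $\kappa$ has nonzero mean, and by symmetry that $\kappa(e_d)>\kappa(-e_d)$. Distances and balls refer to the maximum norm. The first theorem proves the infinite volume conjecture of \cite{LS} for such walks.

\begin{thm}\label{thm:limit}
Let $d\ge1$ and $\lambda\in(0,\infty)$. As $V\uparrow\Z^d$ along any exhaustion, $\pi_V$ converges to a translation invariant measure $\pi$. Moreover, there is a constant $C$ with the following property. If $B_1,\dots,B_k$ are balls of radius $r\ge1$, at distance at least $Cr$ from each other and from $\Z^d\setminus V$, then for every $A$,
\[
\Big\|\pi_V|_{B_1\cup\dots\cup B_k}-\bigotimes_{i}\pi|_{B_i}\Big\|_{TV}\le C_{A,k}\,r^{-A}.
\]
\end{thm}

Now add an active particle at the origin to a sample of $\pi$. Let $s$ be the total number of jumps that follow, and $\mathcal A$ the set of sites from which they are made.

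\begin{thm}\label{thm:aval}
Let $d=2$ and $\lambda\in(0,\infty)$, and suppose $\kappa(e_1)+\kappa(-e_1)>0$. Then
\[
\PP[s\ge n]=n^{-3/7+o(1)},\qquad \PP[|\mathcal A|\ge n]=n^{-1/2+o(1)}.
\]
\end{thm}

\subsection{Deep particles}

Call $x_d$ the \emph{level} of $x$, and put $H_j=\{x:x_d<j\}$. The \emph{lateral} distance ignores the last coordinate. Let $G$ be the Green function of the walk, and $G_V$ that of the walk killed outside $V$. Fix $\beta$ so large that all the functions $\pm x_i-\beta x_d$ have negative drift, and put $\rho(x,y)=|y-x|-\beta(y_d-x_d)$. By the exponential martingale,
\begin{equation}\label{eq:green}
\PP_x[\text{the walk reaches }\{\rho(x,\cdot)\ge r\}]\le Ce^{-cr},\qquad G(x,y)\le Ce^{-c\rho(x,y)}.
\end{equation}
The sum of $G(x,y)$ over a level, in either variable, is at most $C$. It is at most $Ce^{-cn}$ if $y$ lies $n$ levels below $x$.

Let $t$ be large, $b=\lceil\log^2t\rceil$ and $\Lambda=\exp(b^{3/4})$. A quantity is \emph{negligible} if it is $O(t^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement is negligible. We write $X\lesssim Y$ for $X\le b^CY$, and we omit negligible additive errors. Constants depend on $d,\kappa,\lambda$ and on exponents that have been fixed.

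A \emph{system at scale $t$} is a configuration of at most $\Lambda$ particles on a set $V$ of diameter at most $t^3$. It is \emph{full above $a$} if every site of level at least $a$ holds an active particle. The sites of level at least $a+b$ are then called \emph{deep}.

By (P2), letting every particle walk without sleeping bounds the odometer. So w.o.p., if an odometer $u$ vanishes below level $j$, then
\begin{equation}\label{eq:nosleep}
u(x)\le b\cdot\#\{\text{particles starting at some $y$ with $y_d\ge j$ and $\rho(y,x)\le b$}\}.
\end{equation}
The same comparison bounds all moments of $u$ polynomially in the number of particles. We use this to discard negligible events from expectations.

The first lemma is an approximate form of the stationarity in \cite{LL} and of Dhar's formula \cite{Dhar}.

\begin{lem}\label{lem:dhar}
Let $\eta$ be full above $a$, let $U\subset V$, and let $g$ consist of at most $\Lambda^3$ active particles on deep sites. The laws of the $U$-stabilizations of $\eta$ and $\eta+g$ differ negligibly in total variation. The difference $w$ of their odometers satisfies, up to a negligible error,
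\[
\E w(y)=\sum_xg(x)G_V(x,y).
\]
If $\eta\ge\one_V$ there are no errors, whatever $V$ and $g$.
\end{lem}
\begin{proof}
Move the particles of $g$ until they leave $V$. They cannot sleep while they stay at level $a$ or above, and each fails to do so with probability at most $Ce^{-cb}$. What remains is $\eta$ with fresh instructions. Next, with $\varphi=G_V(\cdot,y)$, the sum of $\varphi$ over the particles plus the number of jumps from $y$ is a martingale. So the mean odometer at $y$ is the initial sum of $\varphi$ minus its mean final sum. The mean final sums for $\eta$ and $\eta+g$ agree up to a negligible error.
\end{proof}

For $W\subset V$, let $\partial W$ be the set of sites of $W$ with a neighbor in $V\setminus W$.

\begin{lem}\label{lem:screen}
Let $\eta$ be full above $a$, let $\partial W$ be deep, and let $x\in W$ satisfy $\rho(y,x)\ge b/2$ for all $y\in\partial W$. W.o.p., every execution that leaves $W$ stable has odometer $u_W(\eta)(x)$ at $x$. This holds whatever is done to particles outside $W$, provided at most $\Lambda^2$ particles enter each site of $W$.
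\end{lem}
\begin{proof}
By (P3) the odometer lies between $u_W(\eta)$ and $u_W(\eta+\Lambda^2\one_{\partial W})$. By Lemma \ref{lem:dhar} in $W$ and \eqref{eq:green}, the mean difference of these at $x$ is negligible.
\end{proof}

The proviso holds w.o.p.\ in all our applications, by \eqref{eq:nosleep}.

\begin{lem}\label{lem:feed}
Let $\eta$ be full above $a$ and let $V\setminus U$ be deep. After the $U$-stabilization, the odometer $v$ needed to finish stabilizing satisfies
\[
\E v(y)\le\sum_{x\in V\setminus U}G(x,y).
\]
If $\eta=\one_V$, this holds exactly for all $U\subset V$ and all finite $V$.
\end{lem}
\begin{proof}
The $U$-stabilization $\xi$ has one active particle on each site of $V\setminus U$. Add $\one_{V\setminus U}$ to $\xi$ and $U$-stabilize again. Applied to $\xi$ itself, the same topplings empty $V\setminus U$ and leave $U$ stable, so they dominate $v$ by (P2). Lemma \ref{lem:dhar} gives their mean.
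\end{proof}

We call the $H_j$-stabilization \emph{stage $j$}. The state at stage $j$ has at most one particle per site and is full above $j$. If $j\ge a+b$, Lemma \ref{lem:feed} shows that w.o.p.\ nothing topples below level $j-b/2$ after stage $j$.

\subsection{Forgetting the initial state}

\begin{prop}\label{prop:forget}
Fix $\eps>0$. Consider two systems at scale $t$ on the same rectangular box $V$, both full above $a$. The laws of their final states on $\{x_d\ge a+t^\eps\}$ differ negligibly in total variation.
\end{prop}

\begin{proof}
Let $j\ge a+2b$ and $J=j+\lceil t^{\eps/2}\rceil$. Let $\xi^1,\xi^2$ be the states at stage $j$, coupled in any way. Let $D_j$ be the set of sites in the band $\{j-b\le x_d<j\}$ where they differ. We will extend the coupling to stage $J$ so that
\begin{equation}\label{eq:contract}
\E|D_J|\le\tfrac12\E|D_j|.
\end{equation}
After $b$ repetitions the two bands agree w.o.p. From then on we use the same instructions in both systems. Nothing topples below the band, so the final states agree above it.

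Write $D=D_j$ and condition on $\xi^1,\xi^2$. By Lemma \ref{lem:feed} we may remove the levels below $j-b$ from $V$. There are then $g^1,g^2\le2\cdot\one_D$ with $\xi^1+g^1=\xi^2+g^2$. For the rest of the proof, the final state means the state at stage $J$. Let $F$ be a function of the final state on the band below $J$, which is $1$-Lipschitz for the Hamming distance and vanishes on the empty band. Write $F(\eta)$ for its value when we start from $\eta$. By Kantorovich duality, \eqref{eq:contract} follows if, for $(\xi,g)=(\xi^i,g^i)$,
\begin{equation}\label{eq:goal}
|\E F(\xi+g)-\E F(\xi)|\le|D|/4,
\end{equation}
with an error that is independent of $F$ and has negligible mean. We also follow $M$, the number of particles in the final state.

\step{Step 1: comparing two executions.}
Suppose two executions with the same stacks start from configurations that agree on a set $\Omega\supset\{x_d\ge J-2b\}$. Suppose the numbers of particles that they send into each site of $\Omega$ differ by at most $h$. Let $w,w'$ be the odometers of the avalanches caused by adding $h$ to the two final states. By (P3) and monotonicity, the two odometers differ on $\Omega$ by at most $w+w'$.

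Hence the values of $F$ differ by at most $C\sum(w+w')$, summed over the levels $J-b-1,\dots,J$. The values of $M$ differ by at most $|V\setminus\Omega|+|h|$ plus the number of jumps of the two avalanches that leave $\Omega$. Suppose that at some point of the executions $h$ is known and deep. By Lemma \ref{lem:dhar}, the conditional mean of the first bound is then $\lesssim|h|$. If $V\setminus\Omega$ spans $O(b)$ levels, the conditional mean of the second is $\lesssim|h|+|V\setminus\Omega|$.

\step{Step 2: the thinned avalanche.}
To \emph{release} some active particles \emph{through} a set $\Phi$ is to let them perform independent random walks, one after another, without using the stacks. A walker stops at the first site outside $\Phi$ where no earlier walker has stopped. If it leaves $V$ first, it is \emph{discarded}. Suppose every site of $\Phi$ holds an active particle. Then the walkers move only when they have company, so the release does not change the law of the final state.

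Our releases start outside $\Phi$, so every starting site keeps a stopped walker. A release therefore amounts to changing the destinations of some jumps already made, and (P1) continues to apply.

Put $a_k=j+8b(k+1)$, for those $k\ge0$ with $a_k\le J-10b$. Let $R=C_0b$ with $C_0$ large, and
\[
K=\lceil(\log\log t)^2\rceil,\quad N=K^{d+1},\quad L=K^{d+2},\quad
\theta=\big((1-p)\kappa(e_d)\big)^{L(N+1)}=t^{-o(1)}.
\]
Let $S$ be the final state of $\xi$, and add $g$ to it. In round $k$ we first stabilize $H_{a_k}$, toppling nothing else. Let $P_k$ be the set of sites of level $a_k$ where particles are then waiting.

If $k$ is even, we release all the waiting particles through $\{x_d\ge a_k+2b\}$.

If $k$ is odd, call a site of level $a_k$ a \emph{candidate} if it is within lateral distance $R$ of $P_{k-1}$. Choose a uniformly random translate of the lattice $4R\,\Z^{d-1}$ in level $a_k$. Go through the candidates $z\in P_k$ on this lattice for which $S$ has at least $N$ particles on the segment $\{z+ie_d:0\le i<L\}$. For each one we try a \emph{sweep}. We topple so as to move one waiting particle, and then $N$ of the particles on the segment, straight to $z^+=z+Le_d$. We give up at the first instruction that is not a jump by $e_d$.

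A sweep is completed with conditional probability at least $\theta$. Using an extra coin, we declare it \emph{successful} with conditional probability exactly $\theta$. After a successful sweep we release $N$ particles from $z^+$ through the funnel
\[
\Phi_z=\{y:\rho(z^+,y)\le K,\ y_d\ge z^+_d+K\}.
\]
By \eqref{eq:green}, with probability at least $1/2$ all $N$ walkers stay in $\{\rho(z^+,\cdot)\le K\}$. This set has only $O(K^d)$ sites outside $\Phi_z$, so some walker is then discarded.

W.o.p., all walkers of round $k$ stop within lateral distance $R/4$ of their starting points, at levels between $a_k-b$ and $a_k+3b$.

\step{Step 3: locality.}
By Lemma \ref{lem:feed}, w.o.p.\ the state $S$ and the odometer of $\xi$ are already final on $H_{a_k+b}$ at stage $a_k+2b$. So we may equally run rounds $0,\dots,k$ right after that stage. This leaves a system that is full above $a_k+2b$ and has fresh instructions. Let $\cG_k$ be the information revealed by then, and let $\cG_{-1}$ be trivial. Lemmas \ref{lem:dhar}--\ref{lem:feed} apply given $\cG_k$, and yield the following.

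(a) \emph{The releases of even rounds do not change the law of the final state.} Indeed, at stage $a_k+2b$ the set through which we release is full.

(b) \emph{Suppose there are no releases after round $k$. W.o.p., the avalanche topples no site $x$ with $a_k\le x_d\le a_{k+1}$ at lateral distance more than $R-1$ from $P_k$.} Apply Lemma \ref{lem:screen} given $\cG_{k-1}$. Take for $W$ the union of $H_{a_k-b}$ and the sites below level $a_{k+1}+b$ within lateral distance $R/2$ of $x$. The releases of round $k$ take place outside $W$, so the odometer at $x$ is unchanged if we confine the avalanche to $W$. The confined avalanche does not reach level $a_k$ in $W$, as $W\cap P_k=\emptyset$. In particular, for odd $k$ every site of $P_k$ is a candidate, and $|P_{k+1}|\lesssim|P_k|$ for all $k$.

(c) \emph{Let $k$ be odd. W.o.p., the odometer accumulated after $\cG_{k-1}$ is $\lesssim1$ up to level $a_k+4b$, whichever releases of round $k$ are made.} By Lemma \ref{lem:screen} with $W=H_{a_{k-1}-b}$, it vanishes below level $a_{k-1}-2b$. The even round leaves at most two particles per site, and round $k$ moves at most $N$ particles per release. Now use \eqref{eq:nosleep}.

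(d) \emph{We have $|P_0|\lesssim|D|$ w.o.p., and $|\E M(\xi+g)-\E M(\xi)|\lesssim|D|$.} Consider a site $x$ below level $a_0$ at lateral distance more than $R$ from $D$. There the avalanche is dominated by the one caused by adding two particles to every site of the band at lateral distance more than $R$ from $x$. This addition is deterministic, and is deep for the original system. By Lemma \ref{lem:dhar} it does not topple $x$, w.o.p. This gives the first claim. For the second, use Step 1 with $V\setminus\Omega$ the set of sites below level $a_0$ within lateral distance $R+1$ of $D$. By \eqref{eq:nosleep} we may take $h\lesssim1$, supported just above this set.

\step{Step 4: the effect of one release.}
Let $k$ be odd and let $z$ be a candidate. Let $\Delta$ be the change in the final value of $F$, or of $M$, caused by the release at $z$, when no later releases are made. Put $\Delta=0$ if there is no release at $z$. We claim that
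\begin{equation}\label{eq:one}
|\E[\Delta\mid\cG_{k-1}]|\lesssim\theta e^{-cK}.
\end{equation}

Condition also on the lattice, which we may assume contains $z$. Consider a \emph{provisional} run with the same stacks, coins and walks. In it, $\xi$ is only $U$-stabilized before the thinned avalanche starts, where $U=H_{a_k+2b}\setminus\Phi_z$. Let $\Delta'$ be the corresponding change. By Lemma \ref{lem:feed}, w.o.p.\ the two runs have the same first $k-1$ rounds. In the provisional run the funnel is full at the time of the release. So $\E[\Delta'\mid\cG_{k-1}]=0$.

Let $\mathcal B$ be the event that, on the way from the $U$-stabilization of $\xi$ to stage $a_k+2b$, a particle is sent below the level of $z^+$. Off $\mathcal B$, w.o.p.\ both runs see the same particles and instructions below that level, and so $\Delta=\Delta'$. By Lemma \ref{lem:feed},
\[
\PP[\mathcal B\mid\cG_{k-1}]\le\sum_{x\notin U}\ \sum_{y:\,y_d\le z^+_d}G(x,y)\le Ce^{-cK}.
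\]
In the true run $\mathcal B$ is decided before the sweep. In the provisional run it is decided without reading any further instruction below the level of $z^+$, and the avalanche and the sweep read no others. So in each run, the probability that $\mathcal B$ occurs and the sweep at $z$ succeeds is at most $C\theta e^{-cK}$.

It remains to show that in each run, on this event, the conditional mean of the absolute change is $\lesssim1$. Use Step 1 for the executions with and without the release. Let $V\setminus\Omega$ be the box of sites within lateral distance $2R$ of $z$, with levels in $[a_k-3b,a_k+4b)$.

A site $x$ on a lateral face of this box is at lateral distance at least $2R$ from every lattice point. Apply Lemma \ref{lem:screen} given $\cG_{k-1}$, with $W$ the union of $H_{a_k-b}$ and the sites below level $a_k+6b$ within lateral distance $R$ of $x$. No release of round $k$ touches $W$, so w.o.p.\ the two odometers agree at $x$. They also agree on the bottom face, by taking $W=H_{a_k-b}$. On the top face they differ by $\lesssim1$, by (c).

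So we may take a deterministic $h$, supported on level $a_k+4b$, with $|h|\lesssim1$. In both runs the event in question is decided by an execution that leaves the system full above $a_k+2b$. At that point $h$ is deep. This proves \eqref{eq:one}.

\step{Step 5: counting discarded particles.}
Let $T=\sum_{k\text{ odd}}\E|P_k|$. By (b) and (d), the expected number of candidates over all rounds is $\lesssim T+|D|$. By (a) and \eqref{eq:one}, the releases of any initial set of rounds change $\E F$ and $\E M$ by
\begin{equation}\label{eq:total}
\lesssim\theta e^{-cK}(T+|D|).
\end{equation}
Note that $e^{-cK}$ is smaller than any negative power of $b$.

Next, a candidate's segment rarely has too few particles. By Lemma \ref{lem:dhar}, given $\cG_{k-1}$ the law of $S$ is invariant under adding a particle at a site $x$ of the segment. If $x$ is empty, the new particle sleeps there at once with probability $p$. So a state with $x$ occupied is at least $p$ times as likely as the same state with $x$ empty, up to errors of negligible sum. Hence the segment has fewer than $N$ particles with conditional probability at most $e^{-cL}$. The expected number of discarded particles is therefore at least
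\[
\tfrac12\theta(4R)^{1-d}\big(T-b^Ce^{-cL}(T+|D|)\big).
\]

On the other hand, every discarded particle came from $g$ or from $S$. So their number is at most $|g|+M(\xi)-M^*$, where $M^*$ is the number of particles left by the thinned avalanche. By (d) and \eqref{eq:total}, the mean of this is $\lesssim|D|+\theta e^{-cK}(T+|D|)$. Comparing the two bounds gives
\[
\theta T\lesssim|D|.
\]
Thus \eqref{eq:total} is $o(1)|D|$. Since there are $t^{\eps/2-o(1)}$ rounds, some odd $k$ has $\E|P_k|\le t^{-\eps/3}|D|$.

Make the releases only in the rounds before this $k$. The resulting mean of $F$ is within $o(1)|D|$ of $\E F(\xi+g)$. If we also delete the particles waiting at $P_k$, then w.o.p.\ we get the value $F(\xi)$. Compare these two executions by Step 1, with $\Omega=\{x_d\ge a_k+4b\}$. By (b) and (c) we may take $|h|\lesssim|P_k|$, and $h$ is known at stage $a_k+2b$. So the two means differ by $\lesssim t^{-\eps/3}|D|$. This proves \eqref{eq:goal}.
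\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $S$ be the final state of $\eta=\one_V$, with $V$ finite. Let $x^0$ be a site of level $j$ such that $V$ contains the ball of radius $Cr$ around it. Let $\xi$ be the state at stage $j$, and $v$ the remaining odometer. Let $W$ be the box centered at $x^0$ with height $4r$ and lateral width $C_1r$, where $C_1$ is large. Put $h=\lceil\exp(\log^{4/3}r)\rceil$ on the sites of $\partial W$ of level at least $j-\log^2r$, and $h=0$ elsewhere.

By Lemma \ref{lem:feed} and Markov's inequality, the inflow into $W$ after stage $j$ is at most $h$, except with probability $O(r^{-A})$. In that case
\[
v\le u_W(\xi+h)\le u_V(\xi+h)\qquad\text{on }W.
\]
By Lemma \ref{lem:dhar} and \eqref{eq:green}, the right side equals $v$ within distance $r+1$ of $x^0$, except with probability $O(r^{-A})$. So within distance $r$ of $x^0$, the state $S$ is the stabilization of $\xi+h$ in $W$.

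Given $\xi$, this is a system at scale $r$ that is full above $j$. Apply Proposition \ref{prop:forget} to it and to $\one_W$. We find that the conditional law of $S$ on
\[
Q=\{x:|x-x^0|\le r,\ x_d\ge j+r^\eps\}
\]
is within a total variation distance of mean $O(r^{-A})$ from $\pi_W|_Q$.

The measure $\pi_W$ does not depend on $V$, and $Q$ contains a ball of radius $r/3$. Hence $\pi_V$ converges along every exhaustion to the same limit $\pi$, at the stated rate. The limit is translation invariant because translates of an exhaustion are exhaustions.

Given $k$ balls of radius $r/3$, choose $Q$ to contain the highest one. Those lying below level $j-\log^2r$ are determined by $\xi$, by Lemma \ref{lem:feed}. By the argument above, each of the others is determined by $\xi$ and the unread instructions in a box disjoint from $W$. Both statements fail with probability $O(r^{-A})$. So the highest ball is nearly independent of the rest, and induction on $k$ finishes the proof.
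\end{proof}

The same argument applies to any system at scale $t\ge r$ that is full above $a\le j-2b$, since $h$ is then deep. We record the conclusion for later use:
\begin{equation}\label{eq:mix}
\E\big\|\,\mathrm{Law}(S|_Q\mid\text{stage }j)-\pi|_Q\big\|_{TV}=O(r^{-A}).
\end{equation}

\subsection{Avalanches on the plane}

From now on $d=2$, $V=[-t^2,t^2]^2$ and $S\sim\pi_V$. We add to $S$ a \emph{seed} $g$ of at most $t$ particles on level $0$, within distance $t$ of the origin. Let $w$ be the odometer of the avalanche, and $S'\sim\pi_V$ its final state.

Let $\tilde x$ be the horizontal offset of $x$ from the line through the origin in the direction of the drift. The position at which the walk first reaches level $n$ is a sum of $n$ i.i.d.\ nondegenerate variables. It follows that $G(x,y)\le C(1+|y_2-x_2|)^{-1/2}$. By Azuma's inequality, $G(x,y)\le Ce^{-cb}$ when $|\tilde y-\tilde x|\ge b(1+|y_2-x_2|)^{1/2}$. So by Lemma \ref{lem:dhar}, w.o.p.\ the avalanche stays above level $-b$, and up to level $\ell$ it stays within offset $\lesssim\sqrt\ell$ of the seed.

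\begin{lem}\label{lem:height}
Fix $\eps>0$. W.o.p., for all $1\le\ell\le t$:
\begin{enumerate}
\item[(i)] $w\le t^\eps(|g|+\ell^{1/4})$ on levels up to $\ell$;
\item[(ii)] $w\le t^\eps(|g|\ell^{-1/2}+|g|^{1/2}+\ell^{1/4})$ on levels between $\ell/2$ and $\ell$;
\item[(iii)] if $g=\delta_0$ and $|\mathcal A|\le t$, then $\max w\le t^\eps|\mathcal A|^{1/6}$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $z$ and $n\le3t$, and let $\varphi(x)=G(x,z)$ for $x\in V$ with $x_2>z_2-n$, and $\varphi=0$ elsewhere. Then $\sum\varphi^2\le Cn^{1/2}$.

By Theorem \ref{thm:limit}, the joint cumulants of the occupation variables decay faster than any power of the diameter, away from the boundary of $V$. To see this, group the points into well separated balls of radius comparable to that diameter. So the $q$-th cumulant of $\sum\varphi S$ is at most $C_q(\sum\varphi^2)^{q/2}$, and the same holds for $S'$. Hence $|\sum\varphi(S-S')|\le t^\eps n^{1/4}$ w.o.p.

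Follow the sum of $\varphi$ over the particles during the avalanche. A jump from $x$ changes it on average by at most $-\one_{x=z}+Cn^{-1/2}\one_{x_2=z_2-n}$. The martingale part has bounded increments. Its predictable variation is at most $\sum_xw(x)\sum_e\kappa(e)(\varphi(x+e)-\varphi(x))^2$. Without the factor $w(x)$ this double sum equals $2\sum_x\varphi(x)(\varphi(x)-\sum_e\kappa(e)\varphi(x+e))\le C$. Put $m(i)=\max_{x_2\le i}w(x)$. By Freedman's inequality, w.o.p.
\[
w(z)\le\sum_xg(x)G(x,z)+Cn^{-1/2}\sum_{x_2=z_2-n}w(x)+2t^\eps\big(n^{1/4}+m(z_2+b)^{1/2}\big).
\]

Choose $z_2-n$ just below $-b$, so that the middle term vanishes. This gives $m(\ell)\le t^{2\eps}(|g|+\ell^{1/4}+m(\ell+b)^{1/2})$. Iterating a bounded number of times, starting from $m\le t^C$, proves (i) after renaming $\eps$. Substituting (i) proves (ii).

For (iii), let $z$ maximize $w$ and put $n_0=C'|\mathcal A|^{2/3}$. For some $n\in[n_0,2n_0]$, the level $z_2-n$ contains at most $2|\mathcal A|/n_0$ sites of $\mathcal A$. If $C'$ is large, the middle term is then at most $w(z)/2$, and (iii) follows.
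\end{proof}

Put $j_k=8bk$, and call $\{j_k\le x_2<j_{k+1}\}$ \emph{row $k$}. Stabilize the avalanche in $H_{j_k}$, and let $q_k(z)$ be the number of particles waiting at a site $z$ of level $j_k$. Let $\cF_k$ be generated by $S$ on $H_{j_k}$ and the instructions that the avalanche has read. Call $z$ \emph{tall} if $q_k(z)\ge b^3$, and let $\nu_k$ be the number of tall sites. By Lemma \ref{lem:screen}, w.o.p.\ $w$ is already final below level $j_k-b$. So \eqref{eq:nosleep} gives, for $x$ in row $k$,
\begin{equation}\label{eq:row}
w(x)\le Cb^3+b\sum_{|z_1-x_1|\le R}q_k(z).
\end{equation}
In particular $w(x)\le Cb^5$ unless there is a tall site within lateral distance $R$.

Fix $T\le2t$. Let $Z$ be the sum of $w$ over level $T$, and $Y_k=\E[Z\mid\cF_k]$. This is a nonnegative martingale with $\E Z\le C|g|$. The next lemma says that each tall site makes it fluctuate.

\begin{lem}\label{lem:noise}
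For $m\ge1$, we have $\sum_{k:\,j_{k+1}+b\le T}\E[\nu_k;\,Y_k\le m]\lesssim m|g|$.
\end{lem}
\begin{proof}
We first check that $\pi$ has empty sites. Add a particle at the origin. With probability at least $c_n>0$, all particles on the segment $\{ie_2:0\le i<n\}$ are then moved straight to $ne_2$. By monotonicity and Lemma \ref{lem:dhar}, the origin is visited again with probability at most $Cne^{-cn}$, which is less than $1/2$ for large $n$. By stationarity, a site is empty with probability at least $c_n/2$.

Now $\cF_k$ is w.o.p.\ determined by stage $j_k+b$ and the avalanche in $H_{j_k}$. After these, $S'$ is the final state of a system that is full above $j_k+b$. So by \eqref{eq:mix} with $r=\sqrt b$, there is $c_0>0$ such that w.o.p.
\begin{equation}\label{eq:hole}
\PP[S'(x)=0\mid\cF_k]\ge c_0\qquad\text{for $x$ of level $j_k+4b$ with $|x|\le Ct$.}
\end{equation}

We refine the filtration between $\cF_k$ and $\cF_{k+1}$. First reveal $S$ on row $k$. Then choose a maximal set of tall sites at mutual distances more than $4R$. For each chosen site $z$ in turn, add to the domain $H_{j_k}$ the part of row $k$ within lateral distance $R$ of $z$, and stabilize in the enlarged domain. Finally stabilize all of $H_{j_{k+1}}$.

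During these steps the martingale equals $\Psi(\zeta)$. Here $\zeta$ is the current configuration on $H_{j_{k+1}}$ together with the particles waiting above it, and $\Psi$ averages over the unrevealed part of $S$ and the future instructions. The function $\Psi$ is increasing in $\zeta$. W.o.p., for $y$ of level $j_{k+1}+b$ with $|y|\le Ct$, and for all $\zeta$,
\begin{equation}\label{eq:value}
\Psi(\zeta+\delta_y)\ge\Psi(\zeta)+1-o(1).
\end{equation}
Indeed, adding $\delta_y$ to $S$ and stabilizing preserves the law of $S$, and w.o.p.\ does not touch $H_{j_{k+1}}$. We may do this before moving the particles of $\zeta$. So the extra particle changes the conditional law of the final state negligibly. As in Lemma \ref{lem:dhar}, it adds $\sum_{x_2=T}G_V(y,x)\ge1-o(1)$ to the mean of $Z$.

Consider the step at a tall site $z$. Let $Y$ and $Y'$ be the values of the martingale before and after it. Let $Y^+$ be the value after it if an extra particle is first added at $z$. All probabilities are conditional on the past. We compare $Y^+$ with $Y'$ in two ways.

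Let $b^3$ of the particles at $z$, and then the extra one, walk in turn until they leave the domain, each stopping at the first site where no earlier walker has stopped. Imagine that those that leave then do the same again, until they reach level $j_{k+1}+b$. All these moves are legal. W.o.p.\ only $O(b^2)$ walkers ever stop, and each walker is at least as likely to get through as the previous one. So the extra walker gets through both phases with probability $1-o(1)$, leaving no trace. By \eqref{eq:value}, there is a coupling in which $Y^+\ge Y'+1/4$ with probability $1-o(1)$.

For the same reason, the law of $Y^+$ changes by $o(1)$ if the extra particle is added not at $z$ but at the point $x$ where an independent walk from $z$ first reaches level $j_k+4b$. We may add it at the end of the step. By Lemma \ref{lem:screen}, w.o.p.\ the site $x$ is not visited after the step. So if $S'(x)=0$, then with probability $p$ the extra particle sleeps at $x$ and changes $\Psi$ negligibly. Put $\sigma=\PP[S'(x)=0]$. In this second coupling, $Y^+\le Y'+1/20$ with probability at least $p\sigma-o(1)$.

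Let $\alpha=\PP[|Y'-Y|>1/20]$. The two couplings give
\[
\PP[Y^+\ge Y+1/5]\ge1-\alpha-o(1),\qquad \PP[Y^+\le Y+1/10]\ge p\sigma-\alpha-o(1).
\]
Hence $\alpha\ge p\sigma/2-o(1)$.

On $\{Y_k\le m\}$, the martingale later exceeds $m'=8m/(pc_0)$ with conditional probability at most $pc_0/8$. Together with \eqref{eq:hole}, this shows that each chosen site gives, with probability at least $pc_0/4$ given $\cF_k$, an increment larger than $1/20$ in absolute value from a value at most $m'$. The function $y\mapsto m'(1-e^{-y/m'})$ is concave, and each such increment lowers its mean by at least $c/m'$. So the expected number of such increments is at most $Cm'\,\E Z$. At least $\nu_k/(Cb)$ sites are chosen, and the lemma follows.
\end{proof}

To use this, we must produce tall sites from a single particle.

\begin{lem}\label{lem:grow}
Add a particle at the origin to a sample of $\pi$, and confine the avalanche to $\{|x|\le t,\ x_2\ge-b\}$. With probability at least $t^{-C}$, its odometer is somewhere at least $t^{1/15}$.
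\end{lem}
\begin{proof}
Let $n\ge t^{1/15}$ and $\ell=n^{5/3}\le t^{0.85}$. Take a seed of $n$ particles in an interval of length $\sqrt\ell$, and let $T=j_k$ be close to $2\ell$.

The mean number of jumps on the levels between $\ell/2$ and $\ell$ is at least $cn\ell=c\ell^{8/5}$. By \eqref{eq:row}, the sites with no tall site nearby contribute $\lesssim\ell^{3/2}$. By Lemma \ref{lem:height}(ii), each tall site accounts for at most $\ell^{3/10}t^{o(1)}$ jumps. So the expected number of tall sites in these rows is at least $n\ell^{7/10}t^{-o(1)}$.

Apply Lemma \ref{lem:noise} with $m=\ell^{0.69}$. It shows that most of these tall sites occur when the martingale exceeds $m$. So the martingale exceeds $m$ with probability at least $t^{-C}$. By Doob's inequality for $(Y-m/2)_+$, also $\PP[Z>m/2]\ge t^{-C}$. By \eqref{eq:row}, with probability at least $t^{-C}$ there are at least $\ell^{0.68}$ particles waiting at level $T$, in an interval of length $\lesssim\sqrt\ell$.

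Let these particles walk in turn to level $T+\lceil t^{1/100}\rceil$, each stopping at the first site where no earlier walker has stopped. These moves are legal whatever $S$ is. W.o.p.\ at least $n^{10/9}=\ell^{2/3}$ of them arrive, in an interval of length at most $(n^{10/9})^{5/6}$. By \eqref{eq:mix} with $r=t$ and $\eps=1/200$, the state around and beyond them is a fresh sample of $\pi$, up to a negligible error. Their avalanche w.o.p.\ does not go back more than $b$ levels. So by monotonicity we may repeat the argument with $n^{10/9}$ in place of $n$.

Start from $n_0=\lceil t^{1/15}\rceil$ particles at the origin and do this twenty times. In the last repetition $\ell\approx n_0^{12.3}\le t^{0.85}$, and some site has at least $\ell^{0.17}\ge n_0^2$ jumps. This site lies within distance $t^{0.9}$ of the origin, and the whole event has probability at least $t^{-C}$.

The avalanche is a succession of $n_0$ stationary avalanches of one particle each. One of them makes at least $n_0$ jumps from that site, so a union bound gives the estimate for a single particle. By Lemmas \ref{lem:dhar} and \ref{lem:screen}, confining the avalanche does not change these jumps, w.o.p. By Theorem \ref{thm:limit} we may replace $\pi_V$ by $\pi$.
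\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aval}]
The events $\{s\ge n\}$ and $\{|\mathcal A|\ge n\}$ depend only on the state within distance $n+1$ of the origin. So for $n\le t$ we may work with $\pi_V$. Take $g=\delta_0$ and $T=2t$. The main task is to show that
\begin{equation}\label{eq:area}
\PP[|\mathcal A|\ge n]\le t^{o(1)}n^{-1/2}\qquad(n\le t).
\end{equation}

For $z$ of level $j_{k+1}$, let $B_z$ be the part of row $k$ within lateral distance $2R$ of $z$. Let $E_z$ be the event that the avalanche confined to $H_{j_k}\cup B_z$ sends a particle to $z$. Let $X_{k+1}$ be the number of such $z$, and $X_0=1$. By Lemma \ref{lem:screen}, w.o.p.\ every site visited in row $k+1$ is within lateral distance $R$ of some $z$ for which $E_z$ occurs. So $\mathcal A$ has $\lesssim X_k$ sites in row $k$. Also, $E_z$ requires a particle waiting in $B_z$. This is an $\cF_k$-measurable condition, met by at most $Cb^2X_k$ sites $z$.

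Let $\tau=b^{90}$. Let $\Gamma_z$ be the event that $E_z$ occurs and that there is a tall site in a row after $k$, within distance $3\tau$ of $z$. We claim that for some $\theta'=t^{-o(1)}$ and every $\mathcal E\in\cF_k$,
\begin{equation}\label{eq:transfer}
\PP[\mathcal E\cap\Gamma_z]\ge\theta'\big(\PP[\mathcal E\cap E_z]-\tau^{-1}\PP[\mathcal E]\big).
\end{equation}

Put $i=\lceil\tau^{1/300}\rceil=o(\log t)$. On $E_z$, the particle at $z$ jumps straight to $y=z+3ie_2$ with probability at least $c^{i}=t^{-o(1)}$. The configuration from level $j_{k+1}$ on then dominates $S+\delta_y$.

Condition on stage $j_k+b$ and on the avalanche in $H_{j_k}$, which w.o.p.\ determine $\mathcal E$. By Lemma \ref{lem:feed}, the state on $B_z$ is final at stage $j_{k+1}+i$, except with conditional probability $O(\tau^{-A})$. Apply \eqref{eq:mix} at that stage, with $r=2\tau$ and $\eps=1/400$. Up to an error $O(\tau^{-A})$, the state in the window of Lemma \ref{lem:grow} at scale $\tau$ around $y$ is a sample of $\pi$ independent of $E_z$. So with probability at least $\tau^{-C}$ the particle at $y$ causes $\tau^{1/15}=b^6$ jumps from some site. By \eqref{eq:row}, there is a tall site near that site. This proves \eqref{eq:transfer}.

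Fix $\eps>0$. Let $m=\sqrt n$, and let $k^*$ be the first $k$ with $Y_k>m$. Put $x_k=\E[X_k;\,k\le k^*]$. Apply \eqref{eq:transfer} with $\mathcal E$ the event that $k<k^*$ and a particle is waiting in $B_z$. Given $\mathcal E$, the martingale ever exceeds $mt^\eps$ with probability at most $t^{-\eps}$. Summing over $z$, we get for large $t$
\[
\sum_z\PP\big[\Gamma_z,\ \sup Y\le mt^\eps\big]\ge\theta'x_{k+1}-Cb^2(\theta'\tau^{-1}+t^{-\eps})x_k\ge\theta'(x_{k+1}-x_k/2).
\]
Sum over all $k$ with $j_k\le t$. Each tall site is counted $\lesssim1$ times, so by Lemma \ref{lem:noise} the left side adds up to $\lesssim mt^\eps$. Hence $\sum x_k\le mt^{2\eps}$.

The set $\mathcal A$ is connected, so if $|\mathcal A|\ge n$ it has at least $n$ sites at levels up to $t$. W.o.p.\ only $\lesssim1$ of them lie below level $0$. Therefore
\[
\PP[|\mathcal A|\ge n]\le\PP[k^*<\infty]+\frac{b^C}{n}\sum x_k\le\frac Cm+\frac{mt^{3\eps}}n,
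\]
which is \eqref{eq:area}.

By Lemma \ref{lem:height}(iii), w.o.p.\ $s\le t^\eps|\mathcal A|^{7/6}$ whenever $|\mathcal A|\le t$. So \eqref{eq:area} gives $\PP[s\ge n]\le t^{o(1)}n^{-3/7}$ for $n\le t$. Taking $t=n$ proves both upper bounds.

For the lower bounds, take $t=n$ and $\ell=n^{4/7+\eps}$. Let $s_\ell$ be the number of jumps from levels up to $\ell$. By Lemma \ref{lem:dhar}, $\E s_\ell\ge c\ell$. By the upper bound,
\[
\E[s_\ell;\,s<n]\le\sum_{i<n}\PP[s\ge i]\le n^{4/7+o(1)}=o(\ell).
\]
By Lemma \ref{lem:height}(i) and the bound on the width of the avalanche, $s_\ell\le\ell^{7/4}t^{o(1)}$ w.o.p. Hence $\PP[s\ge n]\ge\ell^{-3/4}t^{-o(1)}$. Since $\eps$ is arbitrary, $\PP[s\ge n]\ge n^{-3/7-o(1)}$.

Finally, by Lemma \ref{lem:height}(iii) with $t=n^2$, the event $\{s\ge n^{7/6+\eps}\}$ w.o.p.\ implies $|\mathcal A|\ge n$. So $\PP[|\mathcal A|\ge n]\ge n^{-1/2-o(1)}$.
\end{proof}

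\begin{thebibliography}{99}
\bibitem{AG} G. Amir and O. Gurel-Gurevich, \emph{On fixation of activated random walks}, Electron. Commun. Probab. 15 (2010).
\bibitem{AFG} A. Asselah, N. Forien and A. Gaudilli\`ere, \emph{The critical density for activated random walks is always less than 1}, Ann. Probab. 52 (2024).
\bibitem{BD} R. Bubley and M. Dyer, \emph{Path coupling: a technique for proving rapid mixing in Markov chains}, Proc. 38th FOCS (1997).
\bibitem{CR} M. Cabezas and L. T. Rolla, \emph{Avalanches in critical activated random walks}, arXiv:2008.05783.
\bibitem{Dhar} D. Dhar, \emph{Self-organized critical state of sandpile automaton models}, Phys. Rev. Lett. 64 (1990).
\bibitem{HJJ} C. Hoffman, T. Johnson and M. Junge, \emph{The density conjecture for activated random walk}, arXiv:2406.01731.
\bibitem{JJM} T. Johnson, M. Junge and J. Meisel, \emph{Stationary activated random walk: regularity, heavy tails, and remixing}, arXiv:2609.31843.
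\bibitem{KMT} M. Kloster, S. Maslov and C. Tang, \emph{Exact solution of stochastic directed sandpile model}, arXiv:cond-mat/0005528.
\bibitem{LL} L. Levine and F. Liang, \emph{Exact sampling and fast mixing of activated random walk}, arXiv:2110.14008.
\bibitem{LS} L. Levine and V. Silvestri, \emph{Universality conjectures for activated random walk}, Probab. Surv. 21 (2024).
\bibitem{PB} M. Paczuski and K. E. Bassler, \emph{Theoretical results for sandpile models of SOC with multiple topplings}, arXiv:cond-mat/0005340.
\bibitem{Rolla} L. T. Rolla, \emph{Activated random walks on $\Z^d$}, Probab. Surv. 17 (2020).
\bibitem{RS} L. T. Rolla and V. Sidoravicius, \emph{Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\Z$}, Invent. Math. 188 (2012).
\bibitem{RT} L. T. Rolla and L. Tournier, \emph{Non-fixation for biased activated random walks}, arXiv:1507.04732.
\bibitem{Shellef} E. Shellef, \emph{An upper bound on the critical density for activated random walks on Euclidean lattices}, arXiv preprint (2008).
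\bibitem{ST} A. Stauffer and L. Taggi, \emph{Critical density of activated random walks on transitive graphs}, Ann. Probab. 46 (2018).
\bibitem{Taggi} L. Taggi, \emph{Absorbing-state phase transition in biased activated random walk}, arXiv:1403.1986.
\end{thebibliography}

\end{document}
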